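\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Abstract interpretation and transitive algebras]{Abstract interpretation, transitive algebras, and invariant subspace lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Transitive algebra problem, invariant subspace, reflexive lattice, abstract interpretation}

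\begin{abstract}
A complete abstraction reduces questions about the invariants of a quantum program to calculations in a lattice. In this paper, we obtain a similar reduction for operator algebras. Starting from a sequence of lattice terms, we construct two bounded operators on a separable complex Hilbert space whose common invariant subspaces are governed by those terms. For every $n\geq 1$, we obtain an operator algebra which is $n$-transitive but not $(n+1)$-transitive. Thus the transitive algebra problem has a negative answer, even if $n$-fold transitivity is assumed for any fixed $n$. We also obtain a strongly dense algebra which is not $\sigma$-weakly dense. Furthermore, every non-trivial algebraic lattice with countably many compact elements is the lattice of common invariant subspaces of two operators. In particular, a reflexive double triangle exists, which answers a question of Halmos.
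\end{abstract}

\maketitle

\section{Introduction}

An algebra of bounded operators on a complex Hilbert space $\h$ is \emph{transitive} if its only closed invariant subspaces are $\{0\}$ and $\h$. In finite dimension, Burnside's theorem says that a unital transitive algebra contains every operator. The \emph{transitive algebra problem}, which goes back to Kadison, asks whether a transitive algebra on an infinite-dimensional space must be strongly dense in $\B(\h)$. The answer is positive if the algebra contains a maximal abelian self-adjoint algebra~\cite{Arv} or a non-zero compact operator~\cite{Lom}. On Banach spaces it is negative, by the examples of Enflo~\cite{Enf} and Read~\cite{Read}. Strong density amounts to $n$-transitivity for all $n$, so a weaker question is whether $2$-transitivity, or $n$-transitivity for some fixed $n$, forces density. For these questions see~\cite{RR,Dix}, and for linear spaces of operators in place of algebras see~\cite{DMR}.

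A related problem asks which lattices are \emph{reflexive}, that is, consist of all closed invariant subspaces of some set of operators. Finite distributive lattices have reflexive realisations in finite dimension. Halmos~\cite{Hal} found one for the pentagon, and asked whether every realisation of the other five-element non-distributive lattice, the \emph{double triangle} $M_3$, is non-reflexive. This is so when two of the three atoms have a closed sum~\cite{LR,Lon}, and when their projections lie in a finite von Neumann algebra~\cite{HY}. To our knowledge, the general question has remained open.

Invariant subspaces also occur in program verification, as the loop invariants of quantum Hoare logic with subspace assertions~\cite{ZYY}. Feng and Li~\cite{FL} related such logics to abstract interpretation~\cite{CC}. They showed that a well-structured lattice of assertions admits a sound and relatively complete logic precisely when it gives a \emph{complete} abstraction, one whose abstract operators reproduce the concrete ones without loss. The support of a state is such an abstraction, whereas the tuples of local subspaces of Yu and Palsberg~\cite{YP} are not.

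In this paper we give a construction that resembles a complete abstraction. We first choose abstract operators on tuples of subspaces, given by lattice terms, and then build a concrete system for which they are exact. Our results are of two kinds.

\begin{enumerate}
\item For every $n\geq1$, two operators on a separable Hilbert space generate an algebra which is $n$-transitive but not $(n+1)$-transitive (Theorem~\ref{thm:finite}). Two further operators generate an algebra which is strongly dense but not $\sigma$-weakly dense (Theorem~\ref{thm:infinite}). Both results come from lattice identities that hold for subspaces of $\C^n$ and fail for subspaces of $\C^{n+1}$.
\item Every algebraic lattice with at least two elements and countably many compact elements is isomorphic to the lattice of common invariant subspaces of two operators (Theorem~\ref{thm:lattice}). This covers all non-trivial finite lattices, and is a Hilbert space counterpart of the Gr\"atzer--Schmidt theorem on congruence lattices~\cite{GS}.
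\end{enumerate}

The case $n=1$ of (1) also follows from any non-scalar operator without non-trivial hyperinvariant subspaces, by taking its commutant. We recall an announcement of such an operator among the 2026 preprints of OpenAI, which we have not been able to check, and so we claim no priority for $n=1$. That route cannot give $n\geq2$, since a commutant leaves the graph of the operator invariant.

Several ingredients are classical. The codes of Sec.~\ref{sec:pre} are the monotone span programs of formulas~\cite{BL,KW}. The inclusions of Sec.~\ref{sec:alg} are those of a Bratteli diagram~\cite{Bra}, and rapidly varying weights are familiar from~\cite{Read}. The terms of Sec.~\ref{sec:diamond} are modelled on Huhn's theory of $n$-distributive lattices~\cite{Huhn}. We prove everything that we need about them.

Sec.~\ref{sec:pre} fixes notation, and Sec.~\ref{sec:alg} constructs the algebras. The results in (1) and (2) are proved in Secs.~\ref{sec:trans} and~\ref{sec:lat}, which are independent of each other. Sec.~\ref{sec:con} lists some remaining questions.

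\section{Preliminaries}\label{sec:pre}

\subsection{Invariant subspaces and transitivity}

Hilbert spaces are complex, and inner products are linear in the second argument. We write $uv^\dagger$ for the operator $w\mapsto \ip{v}{w}u$. For $\A\subseteq\B(\h)$, let $\Lat\A$ be the set of closed subspaces invariant under all members of $\A$. It is a sublattice of the lattice of all closed subspaces.

Let $\h$ be infinite-dimensional. An algebra $\A\subseteq\B(\h)$ is \emph{$n$-transitive} if $\{(ax_1,\dots,ax_n):a\in\A\}$ is dense in $\h^n$ whenever $x_1,\dots,x_n$ are linearly independent. For unital algebras, $1$-transitive means transitive. By the Hahn--Banach theorem, $\A$ is $n$-transitive iff no non-zero functional on $\B(\h)$ of the form
\begin{equation}\label{eq:functional}
b\longmapsto \sum_{i=1}^r\ip{h_i}{bx_i}
\end{equation}
with $r\leq n$ vanishes on $\A$. In a shortest expression of such a functional, both families $(x_i)$ and $(h_i)$ are linearly independent. The algebra is strongly dense iff it is $n$-transitive for every $n$. It is $\sigma$-weakly dense iff the criterion above also holds for $r=\infty$ and square-summable families.

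\subsection{Lattice terms and their codes}

A \emph{term} over a finite set $J$ is built from variables $X_k$, $k\in J$, by the binary operations $\wedge$ and $\vee$. Its \emph{leaves} are the occurrences of variables. We write $k(\ell)$ for the index of the variable at the leaf $\ell$, and $\len(t)$ for the number of leaves of $t$. The \emph{dual} $t^*$ is obtained by interchanging $\wedge$ and $\vee$.

For a tuple $B=(B_k)_{k\in J}$ of subsets of a vector space, $t(B)$ is computed by reading $\wedge$ as intersection and $\vee$ as the sum of sets. For subspaces of a finite-dimensional Hilbert space this is the usual lattice evaluation, and $t(B)^\perp=t^*(B^\perp)$.

\begin{definition}
Let $V$ be a Hilbert space. A $V$-valued \emph{codeword} of $t$ is a function $c$ from the leaves of $t$ to $V$ subject to the following rules, which also define its value $\val_t(c)\in V$.
\begin{enumerate}
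\item If $t$ is a single leaf $\ell$, every $c$ is a codeword, with value $c(\ell)$.
\item If $t=t_1\vee t_2$, the restrictions of $c$ to $t_1$ and $t_2$ must be codewords. The value of $c$ is the sum of their values.
\item If $t=t_1\wedge t_2$, the restrictions must be codewords with the same value. This is the value of $c$.
\end{enumerate}
\end{definition}

Let $K_t$ be the Hilbert space with the leaves of $t$ as an orthonormal basis, and let $Z_t\subseteq K_t$ be the space of scalar codewords. The $V$-valued codewords form the subspace $Z_t\otimes V$ of $K_t\otimes V$. Note that $K_{t^*}=K_t$.

\begin{lemma}\label{lem:code}
Let $t$ be a term.
\begin{enumerate}
\item For subsets $B_k\subseteq V$, the set $t(B)$ consists of the values of the codewords $c$ with $c(\ell)\in B_{k(\ell)}$ for all $\ell$.
\item If $c$ and $c'$ are $V$-valued codewords of $t$ and $t^*$ respectively, then
\[\sum_\ell\ip{c'(\ell)}{c(\ell)}=\ip{\val_{t^*}(c')}{\val_t(c)}.\]
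\item There are an orthogonal decomposition $K_t=\C e_t\oplus S_t\oplus L_t$, with $e_t$ a unit vector, and a number $\kappa_t>0$ such that
\[
Z_t=\C e_t\oplus S_t,\quad Z_{t^*}=\C e_t\oplus L_t,\quad
\val_t=\kappa_t\ip{e_t}{\cdot},\quad \val_{t^*}=\kappa_t^{-1}\ip{e_t}{\cdot}.
\]
\item For every codeword $c$ of $t$ there is a codeword $\tilde c$ with the same value $g$ such that $\|\tilde c(\ell)\|\leq\min\{\|c(\ell)\|,\|g\|\}$ for all $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) is immediate by induction on $t$. So is (2): at a join the induction step reads $\ip{g'}{g_1}+\ip{g'}{g_2}=\ip{g'}{g_1+g_2}$, and a meet is symmetric.

For (3), induction shows that $\val_t$ maps $Z_t$ onto $\C$ and that $\dim Z_t+\dim Z_{t^*}=\len(t)+1$. Put $S_t=\ker\val_t$ and $L_t=\ker\val_{t^*}$. By (2) and a count of dimensions, $Z_{t^*}=S_t^\perp$ and $Z_t=L_t^\perp$. Thus $S_t\perp L_t$, and the orthocomplement of $S_t\oplus L_t$ is the line $Z_t\cap Z_{t^*}$. Choose a unit vector $e_t$ on this line with $\kappa_t:=\val_t(e_t)>0$. Then $\val_{t^*}(e_t)=\kappa_t^{-1}$ by (2).

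For (4), we show that for each $\lambda\in[0,\|g\|]$ there is a scalar codeword $f$ of value $\lambda$ with $0\leq f(\ell)\leq\min\{\|c(\ell)\|,\lambda\}$. This is clear for a leaf. At a meet, use the same $\lambda$ in both subterms. At a join we have $g=g_1+g_2$, so we can write $\lambda=\lambda_1+\lambda_2$ with $0\leq\lambda_i\leq\|g_i\|$ and use $\lambda_i$ in $t_i$. Finally, take $\lambda=\|g\|$ and $\tilde c=f\otimes g/\|g\|$, or $\tilde c=0$ if $g=0$.
\end{proof}

\section{A family of operator algebras}\label{sec:alg}

\subsection{Schemes and their finite levels}

\begin{definition}
A \emph{scheme} consists of non-empty finite sets $J_0,J_1,\dots$ and, for each $m\geq1$, a tuple $t_m=(t_{m,j})_{j\in J_{m-1}}$ of terms over $J_m$. Each term must have at least two leaves, and each variable $X_k$, $k\in J_m$, must occur in some $t_{m,j}$.
\end{definition}

Fix a scheme. We define finite-dimensional Hilbert spaces $E_m=\bigoplus_{k\in J_m}E_{m,k}$, with non-zero orthogonal summands. Let $E_{0,k}=\C$, and for $m\geq1$ let
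\[
E_m=\bigoplus_{j\in J_{m-1}}E_{m-1,j}\otimes K_{t_{m,j}} .
\]
The summand $E_{m,k}$ is spanned by the vectors $u\otimes\ell$ with $k(\ell)=k$. We identify $u\in E_{m-1,j}$ with $u\otimes e_{t_{m,j}}$. Lemma~\ref{lem:code}(3) then gives a second orthogonal decomposition
\[
E_m=E_{m-1}\oplus S_m\oplus L_m,
\]
where $S_m=\bigoplus_jE_{m-1,j}\otimes S_{t_{m,j}}$ and $L_m=\bigoplus_jE_{m-1,j}\otimes L_{t_{m,j}}$. Thus a vector of $E_{m-1}\oplus S_m$ consists of one $E_{m-1,j}$-valued codeword of $t_{m,j}$ for each $j$. The same holds for $E_{m-1}\oplus L_m$ and the dual terms.

Let $\A_m=\bigoplus_{k\in J_m}\B(E_{m,k})$. The map $\bigoplus_j a_j\mapsto\bigoplus_j a_j\otimes I$ is a unital isometric $\dagger$-homomorphism from $\A_{m-1}$ into $\A_m$. The image of $a$ agrees with $a$ on $E_{m-1}$, and leaves $S_m$ and $L_m$ invariant. We regard these maps as inclusions, and put $\A=\bigcup_m\A_m$ and $E=\bigcup_mE_m$. Then every $a\in\A_m$ is block diagonal with respect to
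\begin{equation}\label{eq:blocks}
E=E_m\oplus S_{m+1}\oplus L_{m+1}\oplus S_{m+2}\oplus L_{m+2}\oplus\cdots .
\end{equation}
From now on, $|\cdot|$ denotes the norm of $E$ and the corresponding operator norm. We write $P_m$ for the projection onto $E_m$, and use the symbols $S_m$ and $L_m$ also for the projections onto these subspaces.

\subsection{The weighted completion}

Let $1=\varepsilon_0\geq\varepsilon_1\geq\cdots>0$ be \emph{weights}. Let $\h$ and $\h'$ be the completions of $E$ under the respective norms
\begin{align*}
\|x\|^2&=|P_0x|^2+\sum_{m\geq1}\left(\varepsilon_m^{2}|S_mx|^2+\varepsilon_m^{-2}|L_mx|^2\right),\\
\|h\|_*^2&=|P_0h|^2+\sum_{m\geq1}\left(\varepsilon_m^{-2}|S_mh|^2+\varepsilon_m^{2}|L_mh|^2\right).
\end{align*}
Both are separable infinite-dimensional Hilbert spaces. The pairing $\ip{h}{x}=\lim_m\ip{P_mh}{P_mx}$ identifies $\h'$ isometrically with the conjugate dual of $\h$, and we take the vectors $h_i$ in Eq.~\eqref{eq:functional} from $\h'$.

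By Eq.~\eqref{eq:blocks}, every $a\in\A_m$ extends to a bounded operator on each of $\h$ and $\h'$. Indeed, $E_m$ is finite-dimensional, and on every other block the norm has only been multiplied by a constant. We have $\ip{h}{ax}=\ip{a^\dagger h}{x}$. Our object of study is $\A$ \emph{as a subalgebra of $\B(\h)$}. Note that $a^\dagger$ is in general not the adjoint of $a$ in $\h$.

If $\|x\|\leq1$ and $\|h\|_*\leq1$, then
\begin{equation}\label{eq:basic}
|P_mx|,\ |P_mh|\leq\varepsilon_m^{-1}\qquad\text{and}\qquad |L_mx|,\ |S_mh|\leq\varepsilon_m .
\end{equation}
Also, $\|v\|\leq\varepsilon_m^{-1}|v|$ for $v\in E_m$. For any $x\in\h$ and $h\in\h'$, let
\[
\tau_m(x,h)=\sum_{i>m}\left(|S_ix|\,|S_ih|+|L_ix|\,|L_ih|\right).
\]
By the Cauchy--Schwarz inequality, $\tau_m(x,h)\leq\|x\|\,\|h\|_*$ and $\tau_m(x,h)\to0$. Eq.~\eqref{eq:blocks} gives
\begin{equation}\label{eq:tail}
\left|\ip{h}{ax}-\ip{P_mh}{aP_mx}\right|\leq|a|\,\tau_m(x,h)\qquad(a\in\A_m).
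\end{equation}
The same estimates hold in $\h\otimes V$ and $\h'\otimes V$ for any Hilbert space $V$, with all operators acting on the first factor.

\begin{definition}
Let $1\leq D_1\leq D_2\leq\cdots$. The weights are \emph{$D$-fast} if
\begin{equation}\label{eq:fast}
D_{m+1}\sum_{i>m}D_i\varepsilon_i\leq2^{-m}\varepsilon_m^{10}\qquad\text{for all }m\geq0.
\end{equation}
A statement holds \emph{for sufficiently fast weights} if there is a sequence $D$ such that it holds for all $D$-fast weights.
\end{definition}

The choice $\varepsilon_i=4^{-i}D_i^{-2}\varepsilon_{i-1}^{10}$ is $D$-fast. Increasing $D$ strengthens Eq.~\eqref{eq:fast}, so finitely many statements of this kind can be satisfied together.

The following lemma reduces the number of generators to two.

\begin{lemma}\label{lem:two}
There are $T_1,T_2\in\B(\h)$ which generate a unital algebra with the same norm closure $\overline{\A}$ as $\A$.
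\end{lemma}

\begin{proof}
The algebra $\A_m$ is generated by a diagonal matrix with distinct entries together with the matrix whose blocks have all entries $1$. The non-generating pairs therefore form a proper algebraic subset of $\A_m^2$, and the generating pairs are dense in $\A_m^2$.

For $a\in\A$ and $i\geq1$, consider the pairs $(T_1,T_2)\in\overline{\A}^2$ such that $\|p(T_1,T_2)-a\|<1/i$ for some non-commutative polynomial $p$. They form an open set. This set is dense, because it contains the generating pairs of every $\A_m$ with $a\in\A_m$. Now let $a$ range over a countable spanning set of $\A$ and apply Baire's theorem.
\end{proof}

Invariant subspaces, $n$-transitivity and $\sigma$-weak density depend only on the norm closure. It therefore suffices to prove our results for $\A$.

\subsection{Tuples of subspaces as an abstract domain}

Let $V$ be a Hilbert space. For a tuple $G=(G_k)_{k\in J_m}$ of linear subspaces of $V$, define the concretisation
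\[
\gamma_m(G)=\bigoplus_{k\in J_m}E_{m,k}\otimes G_k\subseteq E_m\otimes V.
\]
This subspace is invariant under $\A_m$. The least tuple whose concretisation contains a given vector lists the supports of the reduced states, on $V$, of the components of that vector. The next lemma says that $t_m$ and $t_m^*$ describe the passage from level $m$ to level $m-1$ exactly.

\begin{lemma}\label{lem:exact}
For every tuple $G$ as above,
\begin{align*}
P_{m-1}\big(\gamma_m(G)\cap((E_{m-1}\oplus S_m)\otimes V)\big)&=\gamma_{m-1}(t_m(G)),\\
P_{m-1}\big(\gamma_m(G)\cap((E_{m-1}\oplus L_m)\otimes V)\big)&=\gamma_{m-1}(t_m^*(G)).
\end{align*}
\end{lemma}

\begin{proof}
The first intersection is spanned by the vectors $u\otimes c$, where $u\in E_{m-1,j}$ and $c$ is a codeword of $t=t_{m,j}$ with $c(\ell)\in G_{k(\ell)}$ for all $\ell$. By Lemma~\ref{lem:code}(3), $P_{m-1}(u\otimes c)=\kappa_t^{-1}u\otimes\val_t(c)$. The first equality now follows from Lemma~\ref{lem:code}(1). The second is proved in the same way.
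\end{proof}

\begin{definition}
An \emph{orbit} of the scheme in $V$ is a sequence of tuples $G_m=(G_{m,k})_{k\in J_m}$ of closed subspaces of $V$ such that, for all $m\geq1$,
\[G_{m-1}=t_m(G_m)\qquad\text{and}\qquad G_{m-1}^\perp=t_m^*(G_m^\perp).\]
\end{definition}

When $V$ is finite-dimensional, the second condition follows from the first.

\section{Lattice identities v.s.\ transitivity}\label{sec:trans}

We first show that a non-trivial orbit in $\C^r$ prevents $r$-transitivity. We then show that $\A$ is $r$-transitive if the terms at each level agree in $\C^r$, in a quantitative sense.

\subsection{Functionals induced by orbits}

\begin{lemma}\label{lem:notdense}
Suppose the scheme has an orbit in $V$ in which the subspaces $G_{0,j}$ are not all equal. Then for sufficiently fast weights there are $x\in\h\otimes V$ and $h\in\h'\otimes V$ such that the functional $b\mapsto\ip{h}{(b\otimes I)x}$ vanishes on $\A$ but not on $\B(\h)$.
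\end{lemma}

\begin{proof}
Choose $j,j'\in J_0$, $g\in G_{0,j}$ and $g'\in G_{0,j'}^\perp$ with $\ip{g'}{g}\neq0$. Let $u\in E_{0,j}$ and $u'\in E_{0,j'}$ be unit vectors. Applying Lemma~\ref{lem:exact} repeatedly, we find $s_m\in S_m\otimes V$ and $l_m\in L_m\otimes V$ such that, for all $m$,
\[
u\otimes g+s_1+\dots+s_m\in\gamma_m(G_m),\qquad
u'\otimes g'+l_1+\dots+l_m\in\gamma_m(G_m^\perp).
\]
These vectors do not depend on the weights. Take $D_m\geq|s_m|+|l_m|$. For $D$-fast weights, the two sequences converge to vectors $x\in\h\otimes V$ and $h\in\h'\otimes V$ respectively.

Every $a\in\A$ preserves $\gamma_m(G_m)$ for all large $m$, and this subspace is orthogonal to $\gamma_m(G_m^\perp)$. Hence $\ip{h}{(a\otimes I)x}=0$. On the other hand, the functional takes the value $\ip{g'}{g}$ at $b=u'u^\dagger P_0$.
\end{proof}

\subsection{Transitivity induced by identities}

A subset of $\C^n$ is \emph{absolutely convex} if it is non-empty, convex, and closed under multiplication by scalars of modulus at most $1$. Sums and intersections of such sets are again absolutely convex.

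\begin{definition}
The tuple $t_m$ is \emph{$n$-collapsing} if there is a constant $\lambda>0$ such that $t_{m,j}(B)\subseteq\lambda\,t_{m,j'}(B)$ for all $j,j'\in J_{m-1}$ and all tuples $B$ of absolutely convex subsets of $\C^n$.
\end{definition}

\begin{lemma}\label{lem:uncertainty}
Let $t_m$ be $n$-collapsing. There is a constant $C_m$, independent of the weights, with the following property. Let $r\leq n$, $y_1,\dots,y_r\in E_{m-1}\oplus S_m$ and $z_1,\dots,z_r\in E_{m-1}\oplus L_m$. If
\[
\Big|\sum_i\ip{z_i}{ay_i}\Big|\leq\delta|a|\qquad\text{for all }a\in\A_m,
\]
then the operator $R=\sum_iy_iz_i^\dagger$ satisfies $|P_{m-1}RP_{m-1}|\leq C_m\delta$.
\end{lemma}

\begin{proof}
For $u\in E_m$, define vectors in $\C^r\subseteq\C^n$ by $Y(u)=(\ip{u}{y_i})_i$ and $Y'(u)=(\ip{u}{z_i})_i$. Then
\[\ip{u}{Ru'}=\ip{Y'(u')}{Y(u)}.\]
Let $B_k$ and $B'_k$ be the images of the unit ball of $E_{m,k}$ under $Y$ and $Y'$. They are absolutely convex. The hypothesis, applied to $a=u'u^\dagger$ with $u,u'\in E_{m,k}$, gives $|\ip{g'}{g}|\leq\delta$ for $g\in B_k$ and $g'\in B'_k$.

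Now take unit vectors $u\in E_{m-1,j}$ and $u'\in E_{m-1,j'}$, and write $t=t_{m,j}$ and $w=t_{m,j'}$. Since each $y_i$ lies in $E_{m-1}\oplus S_m$, the function $\ell\mapsto Y(u\otimes\ell)$ is a codeword of $t$. Its value is $\kappa_tY(u)$, and its entry at $\ell$ belongs to $B_{k(\ell)}$. Arguing likewise for the $z_i$, we get
\[
\kappa_tY(u)\in t(B)\subseteq\lambda\,w(B),\qquad \kappa_w^{-1}Y'(u')\in w^*(B').
\]
By Lemma~\ref{lem:code}(1) and (2), the inner product of a vector in $w^*(B')$ with a vector in $w(B)$ has modulus at most $\len(w)\delta$. Thus
\[
|\ip{u}{Ru'}|\leq\lambda\len(w)\,\kappa_w\kappa_t^{-1}\,\delta .
\]
This bounds each of the finitely many blocks of $P_{m-1}RP_{m-1}$.
\end{proof}

\begin{theorem}\label{thm:collapse}
Suppose $t_m$ is $n_m$-collapsing for each $m$. Then for sufficiently fast weights, $\A$ is $n$-transitive for every positive integer $n\leq\liminf_m n_m$.
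\end{theorem}

\begin{proof}
Take $D_m\geq\max\{C_m,C_{m+1}\}$, with the constants of Lemma~\ref{lem:uncertainty}. Suppose a functional~\eqref{eq:functional} with $1\leq r\leq n$ vanishes on $\A$, where both families $(x_i)$ and $(h_i)$ are linearly independent. Regard the families as vectors $x\in\h\otimes\C^r$ and $h\in\h'\otimes\C^r$, scaled to have norm $1$. Let
\[R_m=\sum_i(P_mx_i)(P_mh_i)^\dagger.\]
Fix $m_0\geq1$ such that $n_m\geq n$ for $m\geq m_0$, and such that both families remain independent after applying $P_{m_0}$. Then $|R_m|\geq|R_{m_0}|>0$ for all $m\geq m_0$.

Put $y=(P_m-L_m)x$ and $z=(P_m-S_m)h$. For $a\in\A_m$,
\[
\ip{z}{ay}=\ip{P_mh}{aP_mx}-\ip{P_mh}{aL_mx}-\ip{S_mh}{ay}.
\]
We bound the first term by Eq.~\eqref{eq:tail} and the other two by Eq.~\eqref{eq:basic}. For $m\geq m_0$, Lemma~\ref{lem:uncertainty} then yields
\begin{equation}\label{eq:boot}
|R_{m-1}|\leq C_m\Big(\tau_m(x,h)+\varepsilon_m\big(|P_mx|+|P_mh|\big)\Big).
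\end{equation}
We use this inequality twice.

First, the bracket is at most $3$, so $|R_m|\leq3D_m$ for $m\geq m_0$. Choose $u_1,\dots,u_r\in E_{m_0}$ biorthogonal to the vectors $P_{m_0}h_i$. Then $P_mx_i=R_mu_i$ for all $m\geq m_0$. In the same way, $P_mh_i$ is the image of a fixed vector under $R_m^\dagger$. Hence there is a constant $M$ such that
\[
|P_mx|+|P_mh|\leq MD_m\qquad(m\geq m_0).
\]

Second, Eq.~\eqref{eq:basic} gives $\tau_m(x,h)\leq\sum_{i>m}\varepsilon_i(|P_ix|+|P_ih|)$. Substituting into Eq.~\eqref{eq:boot} and using Eq.~\eqref{eq:fast}, we obtain
\[
|R_{m-1}|\leq MD_m\sum_{i\geq m}D_i\varepsilon_i\leq2^{1-m}M .
\]
For large $m$, this contradicts $|R_{m-1}|\geq|R_{m_0}|>0$.
\end{proof}

\subsection{Separating the degrees of transitivity}\label{sec:diamond}

For $d\geq2$, define terms over $\{0,\dots,d\}$, with any fixed bracketing, by
\[
p^d=\bigvee_{j\neq k}\Big(X_j\wedge\bigvee_{i\notin\{j,k\}}X_i\Big),\qquad
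q^d_j=p^d\vee\Big(X_j\wedge\bigvee_{i\neq j}X_i\Big)\quad(0\leq j\leq d).
\]
Let $G^d_1,\dots,G^d_d$ be the coordinate axes of $\C^d$, and let $G^d_0$ be the line through $(1,\dots,1)$.

\begin{lemma}\label{lem:diamond}
For each $j$,
\begin{enumerate}
\item $q_j^d(G^d)=G^d_j$;
\item $p^d(B)\subseteq q^d_j(B)\subseteq3p^d(B)$ for every tuple $B$ of absolutely convex subsets of $\C^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $d$ of the $d+1$ lines are independent and span $\C^d$. Thus $p^d(G^d)=\{0\}$, and (1) follows.

For (2), it suffices to show that every $g_j\in B_j\cap\sum_{i\neq j}B_i$ lies in $2p^d(B)$. Choose $g_i\in B_i$, $i\neq j$, with $\sum_{i=0}^dg_i=0$. The linear relations among $d+1$ vectors of $\C^{d-1}$ form a space of dimension at least two. So there is a relation $\sum_ic_ig_i=0$ whose coefficients are not all equal. Choose $k$ to maximise $|c_j-c_k|$. Subtracting $c_k\sum_ig_i$ gives
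\[
g_j=-\sum_{i\notin\{j,k\}}\frac{c_i-c_k}{c_j-c_k}\,g_i .
\]
All these coefficients have modulus at most $2$, by the choice of $k$. Hence $g_j$ belongs to $2\big(B_j\cap\sum_{i\notin\{j,k\}}B_i\big)\subseteq2p^d(B)$.
\end{proof}

\begin{theorem}\label{thm:finite}
For every $n\geq1$, there are two bounded operators on a separable infinite-dimensional Hilbert space which generate a unital algebra that is $n$-transitive but not $(n+1)$-transitive.
\end{theorem}

\begin{proof}
Let $d=n+1$, and take $J_m=\{0,\dots,d\}$ and $t_{m,j}=q^d_j$ at every level. By Lemma~\ref{lem:diamond}, each $t_m$ is $n$-collapsing, and $G_m=G^d$ is an orbit in $\C^{n+1}$. For sufficiently fast weights, $\A$ is $n$-transitive by Theorem~\ref{thm:collapse}, and is not $(n+1)$-transitive by Lemma~\ref{lem:notdense}. Lemma~\ref{lem:two} supplies the two operators.
\end{proof}

\begin{example}[The transitive algebra problem]
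For $n=1$, the three terms $q^2_0,q^2_1,q^2_2$ all compute the majority function on subspaces of $\C$, but they fix any triple of distinct lines in $\C^2$. The strong closure of the resulting algebra is transitive and different from $\B(\h)$. It is not self-adjoint, by the bicommutant theorem. So it is also a counterexample to the reductive algebra problem~\cite{RR}.
\end{example}

\begin{example}[Loop invariants with an auxiliary register]
Scale the operators of Theorem~\ref{thm:finite} so that $\mathcal{E}(\rho)=T_1\rho T_1^*+T_2\rho T_2^*$ is trace-nonincreasing, with adjoints taken in $\h$. Add an idle register $\C^r$. A closed subspace $W\subseteq\h\otimes\C^r$ is preserved by $\mathcal{E}$, as an assertion about supports, iff it is invariant under $T_1\otimes I$ and $T_2\otimes I$. If $r\leq n$, then $W$ is invariant under all of $\B(\h)\otimes I$, so it constrains the register alone. If $r=n+1$, there are further invariants.
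\end{example}

Letting $d$ grow with the level separates strong density from $\sigma$-weak density.

\begin{theorem}\label{thm:infinite}
There are two bounded operators on a separable Hilbert space $\h$ which generate a unital algebra that is strongly dense, but not $\sigma$-weakly dense, in $\B(\h)$.
\end{theorem}

\begin{proof}
Let $d_m=2^{m+1}$ and $J_m=\{0,\dots,d_m\}$. For $m\geq1$, write $d=d_m$ and put
\begin{align*}
w_0&=(X_0\vee X_1\vee\dots\vee X_{d/2})\wedge(X_0\vee X_{d/2+1}\vee\dots\vee X_d),\\
w_j&=X_j\vee X_{j+d/2}\qquad(1\leq j\leq d/2).
\end{align*}
Let $t_{m,j}=w_j(q^d_0,\dots,q^d_d)$. For absolutely convex subsets of $\C^{d-1}$, Lemma~\ref{lem:diamond}(2) gives
\[p^d(B)\subseteq t_{m,j}(B)\subseteq3\len(w_j)\,p^d(B).\]
So $t_m$ is $(d_m-1)$-collapsing. By Theorem~\ref{thm:collapse}, $\A$ is strongly dense for sufficiently fast weights.

Let $V=\ell^2$. Cutting the coordinates into consecutive blocks of length $d=d_m$ identifies $V$ with $\C^d\otimes\ell^2$. Put $G_{m,k}=G^d_k\otimes\ell^2$. In $\C^d=\C^{d/2}\oplus\C^{d/2}$ we have
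\[
t_{m,j}(G^d)=w_j(G^d)=G^{d/2}_j\oplus G^{d/2}_j ,
\]
and therefore $t_m(G_m)=G_{m-1}$. Tensoring subspaces of $\C^d$ with $\ell^2$ preserves sums, intersections and orthocomplements, so the dual condition holds as well. Thus $(G_m)$ is an orbit. For sufficiently fast weights, Lemma~\ref{lem:notdense} gives a non-zero $\sigma$-weakly continuous functional which vanishes on $\A$. We conclude by Lemma~\ref{lem:two}.
\end{proof}

\section{Orbits v.s.\ invariant subspaces}\label{sec:lat}

We now determine $\Lat\A$ for an arbitrary scheme. Identify a tuple of subspaces of $\C$ with the set of indices at which it is non-zero. An orbit in $\C$ is then a sequence $F=(F_m)$ of sets $F_m\subseteq J_m$ with $F_{m-1}=t_m(F_m)$, the terms being read as Boolean formulas. In this notation $\gamma_m(F_m)=\bigoplus_{k\in F_m}E_{m,k}$. Let $\mathcal{O}$ be the set of orbits in $\C$, ordered by inclusion at every level, and define
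\[
\gamma(F)=\{x\in\h:\dist(x,\gamma_m(F_m))\to0\},
\]
where distance is measured in $\h$. This is a closed subspace. It is invariant, because each $a\in\A$ is bounded and preserves $\gamma_m(F_m)$ for all large $m$.

\subsection{A dichotomy for invariant subspaces}

Let $N_m$ be the largest of the numbers $\len(t)\max\{\kappa_t,\kappa_t^{-1}\}$ for $t=t_{m,j}$, and let $\Pi_m=\prod_{i=1}^m(2N_i)$. Throughout this section the weights are $D$-fast, with
\[D_m\geq5\,\Pi_m\,\#J_m .\]
In particular, $D_m\geq10$, $D_m\varepsilon_m\leq\varepsilon_{m-1}$, and $D_m\varepsilon_m\to0$.

\begin{lemma}\label{lem:trim}
For every $y\in E_{m-1}\oplus S_m$ there is $a\in\A_m$ with $|a|\leq1$ such that
\[
ay\in E_{m-1}\oplus S_m,\qquad P_{m-1}ay=P_{m-1}y,\qquad|ay|\leq N_m|P_{m-1}y|.
\]
The same holds with $L_m$ in place of $S_m$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:code}(4) to each of the codewords that make up $y$. By Lemma~\ref{lem:code}(3), the resulting vector $\tilde y$ has the three properties required of $ay$. For each $k$, the component of $\tilde y$ in $E_{m,k}$ is no longer than that of $y$. So a contraction in $\A_m$ maps $y$ to $\tilde y$. For $L_m$, use the dual terms.
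\end{proof}

Fix $W\in\Lat\A$, and let $W^\circ\subseteq\h'$ be its annihilator. Since $\A^\dagger=\A$, the subspace $W^\circ$ is invariant under $\A$ too. Let $Q_{m,k}x$ be the component of $P_mx$ in $E_{m,k}$, and put
\begin{align*}
\xi_{m,k}&=\sup\{|Q_{m,k}x|:x\in W,\ \|x\|\leq1\},\\
\eta_{m,k}&=\sup\{|Q_{m,k}h|:h\in W^\circ,\ \|h\|_*\leq1\}.
\end{align*}
The next lemma shows that exactly one of these two numbers is at most $\theta_m:=\varepsilon_m^4/3$.

\begin{lemma}\label{lem:dich}
For all $m$ and $k\in J_m$,
\begin{enumerate}
\item $\xi_{m,k}+\eta_{m,k}\geq\varepsilon_m$;
\item $\xi_{m,k}\,\eta_{m,k}\leq\theta_m^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $v\in E_{m,k}$ with $|v|=1$, and let $x$ be its orthogonal projection onto $W$ in $\h$. Then $\|x\|\leq\varepsilon_m^{-1}$, and $\|v-x\|=\dist(v,W)\leq\eta_{m,k}$ by duality. Hence
\[
1\leq|Q_{m,k}x|+|Q_{m,k}(v-x)|\leq\varepsilon_m^{-1}(\xi_{m,k}+\eta_{m,k}).
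\]

For (2), let $x\in W$ and $h\in W^\circ$ have norm at most $1$. Choose a contraction $a_m\in\A_m$ with
\[\ip{P_mh}{a_mP_mx}=|Q_{m,k}x|\,|Q_{m,k}h|,\]
and put $x^m=a_mx$ and $h^m=h$. For $i>m$, define $x^i=a_ix^{i-1}$ and $h^i=b_ih^{i-1}$, where $a_i,b_i\in\A_i$ are the contractions given by Lemma~\ref{lem:trim} for
\[
y_i=(P_i-L_i)x^{i-1}\qquad\text{and}\qquad z_i=(P_i-S_i)h^{i-1}
\]
respectively. Then $x^i\in W$ and $h^i\in W^\circ$. Let $f_i=\ip{P_ih^i}{P_ix^i}$. Our aim is to bound $f_m$.

The vectors $x^i$ and $h^i$ are the images of $x$ and $h$ under contractions in $\A_i$. By Eq.~\eqref{eq:blocks}, their components beyond level $i$ are no longer than those of $x$ and $h$. This has two consequences. First, Eq.~\eqref{eq:tail} gives $|f_i|\leq\tau_i(x,h)$, so $f_i\to0$. Second, Eq.~\eqref{eq:basic} gives $|L_ix^{i-1}|,|S_ih^{i-1}|\leq\varepsilon_i$, so
\[
|P_ix^i-a_iy_i|\leq\varepsilon_i,\qquad|P_ih^i-b_iz_i|\leq\varepsilon_i .
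\]

Let $\mu_i=\max\{1,|P_ix^i|,|P_ih^i|\}$. We have $\mu_m\leq\varepsilon_m^{-1}$ and $|a_iy_i|,|b_iz_i|\leq N_i\mu_{i-1}$, and hence $\mu_i\leq2N_i\mu_{i-1}$. As $S_i\perp L_i$, the inner product $\ip{b_iz_i}{a_iy_i}$ involves only the components in $E_{i-1}$, and so it equals $f_{i-1}$. It follows that
\[
|f_i-f_{i-1}|\leq3N_i\mu_{i-1}\varepsilon_i\leq3\Pi_i\varepsilon_i\varepsilon_m^{-1}\leq D_i\varepsilon_i\varepsilon_m^{-1}.
\]
Summing over $i>m$ and using Eq.~\eqref{eq:fast}, we get $f_m\leq\varepsilon_m^9/10\leq\theta_m^2$. Now take the supremum over $x$ and $h$.
\end{proof}

\subsection{Completeness of the abstraction}

\begin{theorem}\label{thm:complete}
For every scheme and sufficiently fast weights, $\gamma$ is an order isomorphism from $\mathcal{O}$ onto $\Lat\A$.
\end{theorem}

\begin{proof}
Given $W\in\Lat\A$, define its abstraction $F$ by $F_m=\{k\in J_m:\eta_{m,k}\leq\theta_m\}$. By Lemma~\ref{lem:dich},
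\begin{equation}\label{eq:gap}
\begin{aligned}
k\in F_m&\ \Longrightarrow\ \eta_{m,k}\leq\theta_m\ \text{ and }\ \xi_{m,k}>\varepsilon_m/2,\\
k\notin F_m&\ \Longrightarrow\ \xi_{m,k}\leq\theta_m\ \text{ and }\ \eta_{m,k}>\varepsilon_m/2.
\end{aligned}
\end{equation}
The proof has three steps.

(i) \emph{$F$ is an orbit.} Suppose $j\in t_m(F_m)$, and let $v\in E_{m-1,j}$ with $|v|=1$. By Lemma~\ref{lem:exact}, there is $s\in S_m$ with $v+s\in\gamma_m(F_m)$. As $\A_m$ preserves $\gamma_m(F_m)$, Lemma~\ref{lem:trim} allows us to assume $|v+s|\leq N_m$. For $h$ in the unit ball of $W^\circ$,
\[
|\ip{h}{v}|\leq|\ip{h}{v+s}|+|\ip{h}{s}|\leq N_m(\#J_m\,\theta_m+\varepsilon_m)\leq\varepsilon_{m-1}/5 .
\]
Thus $\eta_{m-1,j}\leq\varepsilon_{m-1}/5$, and $j\in F_{m-1}$ by Eq.~\eqref{eq:gap}.

If $j\notin t_m(F_m)$, then $j\in t_m^*(J_m\setminus F_m)$. Now there is $l\in L_m$ with $v+l\in\gamma_m(J_m\setminus F_m)$ and $|v+l|\leq N_m$. Pairing with the unit ball of $W$ gives $\xi_{m-1,j}\leq\varepsilon_{m-1}/5$ in the same way. So $j\notin F_{m-1}$.

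(ii) \emph{$W=\gamma(F)$.} Let $\beta_m=\#J_m\,\theta_m/\varepsilon_m$, which tends to $0$. For $x$ in the unit ball of $W$, discard the components of $P_mx$ outside $F_m$. This gives
\[\dist(x,\gamma_m(F_m))\leq\|x-P_mx\|+\beta_m,\]
so $W\subseteq\gamma(F)$. Conversely, for $v\in\gamma_m(F_m)$, duality gives
\[\dist(v,W)\leq\#J_m\,\theta_m|v|\leq\beta_m\|v\|.\]
Every vector of $\gamma(F)$ is the limit of a sequence $v_m\in\gamma_m(F_m)$, and therefore belongs to $W$.

(iii) \emph{For any orbits $F$ and $F'$, $\gamma(F)\subseteq\gamma(F')$ iff $F\leq F'$.} Sufficiency is clear. For necessity, suppose $k\in F_m\setminus F'_m$, and take $v\in E_{m,k}$ with $|v|=1$. By Lemmas~\ref{lem:exact} and~\ref{lem:trim}, there are series
\[x=v+\sum_{i>m}s_i,\qquad h=v+\sum_{i>m}l_i\qquad(s_i\in S_i,\ l_i\in L_i)\]
such that $P_ix\in\gamma_i(F_i)$ and $P_ih\in\gamma_i(J_i\setminus F'_i)$, with $|P_ix|,|P_ih|\leq\Pi_i$, for all $i>m$. Since $\sum_i\Pi_i\varepsilon_i<\infty$, we have $x\in\h$ and $h\in\h'$. Clearly $x\in\gamma(F)$. The vector $h$ annihilates $\gamma_i(F'_i)$ for all $i>m$, and hence annihilates $\gamma(F')$. But $\ip{h}{x}=1$, so $x\notin\gamma(F')$.
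\end{proof}

\subsection{Operators induced by algebraic lattices}

An element $k$ of a complete lattice is \emph{compact} if, whenever $k$ lies below the join of a set, it lies below the join of a finite subset. The lattice is \emph{algebraic} if every element is a join of compact elements. All finite lattices are algebraic.

\begin{theorem}\label{thm:lattice}
Let $\Lambda$ be an algebraic lattice with at least two elements and at most countably many compact elements. Then there are bounded operators $T_1,T_2$ on a separable infinite-dimensional Hilbert space such that $\Lat\{T_1,T_2\}\cong\Lambda$.
\end{theorem}

\begin{proof}
Let $J_0\subseteq J_1\subseteq\cdots$ be non-empty finite sets whose union is the set of non-zero compact elements. For $j\in J_{m-1}$, put
\[
t_{m,j}=X_j\vee\bigvee_{U\subseteq J_m,\ j\leq\bigvee U}\ \bigwedge_{k\in U}X_k .
\]
Each set $U$ here is non-empty, and $U=J_m$ occurs, so this is a scheme. Its orbits in $\C$ are the sequences satisfying
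\begin{equation}\label{eq:closure}
F_{m-1}=\Big\{j\in J_{m-1}:j\leq\bigvee F_m\Big\}\qquad(m\geq1).
\end{equation}
Each $c\in\Lambda$ gives an orbit, namely $F_m=\{k\in J_m:k\leq c\}$. This map $\Lambda\to\mathcal{O}$ is an order embedding, because $\Lambda$ is algebraic.

To see that it is onto, let $F$ be any orbit. By Eq.~\eqref{eq:closure}, the elements $\bigvee F_m$ increase with $m$, and $F_m\cap J_{m-1}\subseteq F_{m-1}$. Let $c=\bigvee_m\bigvee F_m$. Every element of $F_m$ lies below $c$. Conversely, let $k\in J_m$ and $k\leq c$. By compactness, $k\leq\bigvee F_i$ for some $i>m$. Thus $k\in F_{i-1}\cap J_m\subseteq F_m$.

Hence $\Lambda\cong\mathcal{O}$, and the result follows from Theorem~\ref{thm:complete} and Lemma~\ref{lem:two}.
\end{proof}

\begin{example}[A reflexive double triangle]
Take $\Lambda=M_3$. We obtain two operators with exactly three non-trivial common closed invariant subspaces. Any two of these meet in $\{0\}$ and have dense sum. So a realisation of the double triangle can be reflexive, which answers the question of Halmos~\cite{Hal}.
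\end{example}

\begin{corollary}
Every countable lattice embeds in the lattice of closed subspaces of $\ell^2$. Consequently, an identity in $\wedge$ and $\vee$ holds for closed subspaces of $\ell^2$ iff it holds in all lattices.
\end{corollary}

\begin{proof}
A lattice embeds in the lattice of its ideals, the empty ideal included. The latter is algebraic, and its compact elements are the principal ideals and the empty one. So Theorem~\ref{thm:lattice} applies. An identity that fails in some lattice fails in a countable one.
\end{proof}

\section{Conclusion}\label{sec:con}

We have built operator algebras from lattice terms, in such a way that tuples of subspaces describe their invariant subspaces exactly. The construction separates all the degrees of transitivity on Hilbert space, and separates strong density from $\sigma$-weak density. It also realises every non-trivial algebraic lattice with countably many compact elements as a reflexive lattice.

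Our algebras are non-commutative, and the results do not decide the invariant subspace problem for a single operator. Two questions closer to the present method remain. The first is to describe all invariant subspaces in $\h\otimes\C^r$ for an arbitrary scheme and $r\geq2$, where the proof of Lemma~\ref{lem:trim} no longer applies. The second is to characterise all complete lattices that have a reflexive realisation on a separable Hilbert space.

\end{document}
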